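\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{inductivehyp}[thm]{Inductive Hypothesis}
\newtheorem*{mainthm}{Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\h}{\mathrm{h}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\res}{\restriction}

\begin{document}

\title{The $\omega_2$-Suslin hypothesis without large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the nonexistence of $\omega_2$-Suslin trees is consistent relative to \textsf{ZFC}. It holds in a cardinal preserving generic extension of $L$. In particular, $\Box_{\omega_1}$ does not imply that there is an $\omega_2$-Suslin tree.
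\end{abstract}

\maketitle

Solovay and Tennenbaum \cite{ST} needed nothing beyond \textsf{ZFC} to build a model without $\omega_1$-Suslin trees. The models without $\omega_2$-Suslin trees in the literature all come from large cardinals. A weakly compact cardinal is collapsed to obtain the tree property at $\omega_2$ in \cite{M}, and to obtain the $\omega_2$-Suslin hypothesis with \textsf{CH} in the theorem of Laver and Shelah \cite{LS}; see also the preprint \cite{AG} concerning \textsf{GCH}. Krueger \cite{K} strengthened the Laver-Shelah conclusion to a club isomorphism property, starting from an ineffable cardinal.

Several theorems suggest that large cardinals are unavoidable here. Jensen \cite{J} and Gregory \cite{G} built $\omega_2$-Suslin trees from instances of incompactness together with diamond or \textsf{GCH}. Shelah and Stanley \cite{SS} proved that if \textsf{CH} holds and there is no $\omega_2$-Suslin tree, then $\omega_2$ is inaccessible in $L$. Rinot \cite{R} showed that under \textsf{GCH} it is weakly compact in $L$, and \cite{LR} gives related bounds at higher cardinals. Each of these results depends on cardinal arithmetic, so they do not determine whether the $\omega_2$-Suslin hypothesis by itself has any strength. We prove that it has none.

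\begin{mainthm}
Assume $V = L$. There is an $\omega_2$-c.c.\ forcing poset which preserves $\omega_1$ and forces that there are no $\omega_2$-Suslin trees. Hence, if \textsf{ZFC} is consistent, then so is \textsf{ZFC} together with $\Box_{\omega_1}$ and the $\omega_2$-Suslin hypothesis.
\end{mainthm}

By \cite{SS}, such a forcing must destroy \textsf{CH}, so the countable conditions of \cite{LS} and \cite{K} are not available. We use finite conditions to add to each $\omega_2$-Aronszajn tree a set of $\omega_2$ many nodes, only countably many of which lie below any one node. A countable model $N$ serving as a side condition promises that every chosen node of height less than $\sup(N \cap \omega_2)$ either belongs to $N$, or follows some branch in $N$ for as long as $N$ can see and then leaves it.

There are two main difficulties. When a condition is reflected into a model, the reflected nodes have to avoid the branches belonging to other models. We handle this by reflecting many times and discarding the copies which fail. Secondly, a reflected node may lie in the common part of two isomorphic models, and then both models have to know the branch which it follows. For this we show that a branch up to level $\delta$ can be recovered from the part of the generic filter below $\delta$.

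Models as side conditions are due to Todor\v{c}evi\'{c} \cite{T}. Markers, and the copying of models along isomorphisms, come from Asper\'o and Mota \cite{AM}. Our promise is related to the one used by Mohammadpour \cite{Mo} to specialize a tree of height $\omega_2$ under \textsf{PFA}. The use of pairs of conditions which agree on a model of size less than the future $\omega_2$ is adapted from \cite{LS} and \cite[Sections 6 and 7]{K}.

\bigskip

Section 1 collects facts about countable models and Section 2 defines the iteration. Section 3 proves the chain condition and introduces pairs of conditions. Sections 4 and 5 prove a reflection result which gives the preservation of $\omega_1$. Section 6 applies it to branches, and Section 7 finishes the proof.

\section{Countable models}

We work in $L$. We only use \textsf{GCH} and the following two objects (see \cite{D}). Fix a $\Box_{\omega_2}$-sequence $\langle C_\zeta : \zeta < \omega_3 \rangle$. Fix distinct functions $k_\eta : \omega_2 \to 2$, for $\eta < \omega_3$, such that $\{ k_\eta \res \gamma : \eta < \omega_3 \}$ has size at most $\omega_1$ for every $\gamma < \omega_2$. Let $\HH$ be $(H(\omega_3),\in)$ expanded by these two sequences and a well-ordering of type $\omega_3$. The word ``least'' refers to this well-ordering.

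A \emph{model} is a countable elementary substructure $N$ of $\HH$. Its \emph{height} is $\h(N) := N \cap \omega_1$. For $t \le \omega_1$, let
$$
N_t := \{ f(i) : f \in N \text{ is a function on } \omega_1, \ i < \max(t,\h(N)) \},
$$
and let $N^\infty := N_{\omega_1}$. Thus $N_t = N$ for $t \le \h(N)$. A countable ordinal $t$ is \emph{$N$-closed} if $t \le \h(N)$ or $N_t \cap \omega_1 = t$. These ordinals form a club. The next lemma is standard and will be used without comment.

\begin{lemma}
Let $M$ and $N$ be models.
\begin{enumerate}
\item If $t$ is $N$-closed or $t = \omega_1$, then $N_t$ is elementary in every expansion of $\HH$ in which $N$ is. Also $N^\infty \cap \omega_2 = \sup(N \cap \omega_2)$.
\item If $N \subseteq M$, then $\h(M)$ is $N$-closed and $M \cap N^\infty = N_{\h(M)}$.
\item If $\h(M) \le \h(N)$ and $Z \in M \cap N$ has size at most $\omega_1$, then $M \cap Z \subseteq N$. So $M \cap H(\omega_1) \subseteq N$, and $M \cap N \cap \omega_2$ is an initial segment of $M \cap \omega_2$.
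\end{enumerate}
\end{lemma}

For $0 < \alpha < \omega_2$, let $\alpha[t]$ be the image of $t$ under the least surjection of $\omega_1$ onto $\alpha$. If $\alpha \in M$, then $M \cap \alpha = \alpha[\h(M)]$.

Suppose that $\zeta$ is a limit point of $N \cap \omega_3$ and $\zeta^* = \min((N \cap \omega_3) \setminus \zeta)$ exists. Then $C_\zeta = C_{\zeta^*} \cap \zeta$ by coherence, so $C_\zeta \cap \eta \in N$ for all $\eta \in N \cap \zeta$. We call $N$ \emph{tame} if this last conclusion also holds for $\zeta = \sup(N \cap \omega_3)$. If $N$ is tame, then so is $N_t$ for all $N$-closed $t$.

Every expansion of $\HH$ in a countable language has tame countable elementary substructures containing any given set. Namely, take an elementary substructure $B$ of size $\omega_2$ with $\beta := B \cap \omega_3 \in \omega_3$, and intersect it with a countable one containing $B$. This works because each proper initial segment of $C_\beta$ is finite or differs finitely from some $C_\gamma$ with $\gamma < \beta$, and so is in $B$.

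\begin{lemma}\label{trace}
Let $M$ and $N$ be models, where $N$ is tame and $\h(M) \le \h(N)$. For every $\theta \in M$ there is $Z \in M$ such that $M \cap N \cap \theta = M \cap Z$.
\end{lemma}

\begin{proof}
Using the well-ordering, we may assume that $\theta$ is an ordinal. Let $S := M \cap N \cap \theta$. Fix $\delta \le \omega_2$ in $M$ with $M \cap N \cap \omega_2 = M \cap \delta$. Let $e_\eta$ be the least surjection of $\omega_2$ onto $\eta+1$. For $\eta \in S$ we have $S \cap (\eta+1) = M \cap e_\eta[\delta]$. So we may assume that $S$ is nonempty and $\zeta := \sup(S) \notin S$.

Let $\zeta^* := \min((M \cap \omega_3) \setminus \zeta)$. For $\eta \in S$, the set $C_\zeta \cap \eta = C_{\zeta^*} \cap \eta$ is in $M \cap N$. Hence $S \cap C_\zeta$ is cofinal in $\zeta$, and it consists of those members of $C_{\zeta^*}$ whose index is in $M \cap \delta$. Let $Z$ be the union of the sets $e_\eta[\delta]$, where $\eta$ ranges over the members of $C_{\zeta^*}$ with index less than $\delta$.
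\end{proof}

\section{The forcing iteration}

By recursion on $\xi < \omega_3$ we define a forcing poset $\p_\xi \subseteq H(\omega_3)$ and a $\p_\xi$-name $\dot T_\xi \in H(\omega_3)$. It will name a tree of height $\omega_2$ whose level $\alpha$ is a subset of $\{ \alpha \} \times \omega_1$ containing $t_\alpha := (\alpha,0)$. Fix a list of $H(\omega_3)$ in type $\omega_3$ in which each set occurs cofinally often. We let $\dot T_\xi$ be entry $\xi$ of the list if this is such a name, and otherwise a name for a chain. For a node $u$, we write $u \res \gamma$ for its restriction to level $\gamma$. The tree $T_\xi$ is treated at coordinate $\xi+1$, and is called the tree at that coordinate.

Let $\HH_\xi$ be the expansion of $\HH$ by all relations which are definable in $(H(\omega_4),\in)$ from $\HH$, $\langle \HH_\zeta : \zeta < \xi \rangle$, and $\langle \p_\zeta, \dot T_\zeta : \zeta \le \xi \rangle$. A \emph{$\xi$-model} is a countable elementary substructure of $\HH_\xi$, and its \emph{$\xi$-type} is its transitive collapse as such a structure. A \emph{$\xi$-isomorphism} is an isomorphism of such structures.

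A $\xi$-model $K$ contains $\xi$. It is a $\zeta$-model for every $\zeta \in K \cap \xi$, and its $\zeta$-type can be read off from its $\xi$-type and $\ot(K \cap \zeta)$. A $\xi$-isomorphism defined on $K$ sends each $\xi$-model in $K$ to a $\xi$-model of the same $\xi$-type.

A \emph{layer} is a pair $(\bar K,\tau)$, where $\bar K$ is the transitive collapse of a model and $\tau$ is a hereditarily countable sequence. Its height is $\omega_1^{\bar K}$. We denote a layer by its height $\nu$, and write $\bar K_\nu$ and $\tau_\nu$ for its components.

\begin{definition}
A \emph{$\xi$-preframe} consists of the following.
\begin{enumerate}
\item A club $O \subseteq \omega_1$, whose members are called \emph{open}.
\item Finitely many layers with distinct open heights. For each layer $\nu$, the set $O \cap \nu$ is unbounded in $\nu$ and belongs to $\bar K_\nu$, and all lower layers belong to $H(\omega_1)^{\bar K_\nu}$.
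\item Finitely many \emph{marked models}. Each is a tame model $N$, such that all open ordinals are $N$-closed, together with:
\begin{enumerate}
\item a \emph{marker} $\sigma_N \le \xi$, such that $N_t$ is an $\eta$-model whenever $t$ is $N$-closed and $\eta \in N_t \cap \sigma_N$;
\item for each layer $\nu > \h(N)$, a member of $\bar K_\nu$ called the \emph{position} of $N$, and an initial segment $a(N,\nu)$ of $N_\nu \cap \sigma_N$, whose members are \emph{active} for $N$ at $\nu$.
\end{enumerate}
\item Finitely many \emph{points} $(\eta,\alpha) \in \xi \times \omega_2$, where the \emph{coordinate} $\eta$ is a successor ordinal.
\end{enumerate}
\end{definition}

The same model may occur several times with different data. The point $(\eta,\alpha)$ says that $t_\alpha$ is one of the chosen nodes of the tree at $\eta$.

A \emph{cover} of $N$ at $\nu$ is a model $K$ with $N \in K$ whose transitive collapse is $\bar K_\nu$ and sends $N$ to its position. The restriction of this collapsing map to $N_\nu$ depends only on $N$ and its position, and we denote it by $c^N_\nu$. The cover \emph{fits} $\eta$ if it is an $\eta$-model and, for all $\zeta \in K \cap (\eta+1)$, its $\zeta$-type is $\tau_\nu(\ot(K \cap \zeta))$. It is \emph{full} if it fits every member of $a(N,\nu)$. If two covers at $\nu$ both fit $\eta$ and collapse $\eta$ to the same ordinal, then the isomorphism between them is an $\eta$-isomorphism.

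\begin{definition}
A pair $x = (\eta,\alpha) \in \sigma_N \times \omega_2$ \emph{enters $N$ at $\mu$} if $\mu > \h(N)$ is a layer and:
\begin{enumerate}
\item $x \notin N_\mu$, and $x \in N_t$ for all open $t > \mu$;
\item $k_\eta \res \gamma \in N_\mu$ for all $\gamma \in N_\mu \cap (\alpha+1)$;
\item if $\eta \in N_\mu$, then $\eta \in a(N,\mu)$.
\end{enumerate}
It enters \emph{from the side} if in addition $N_\mu \cap \alpha \subseteq \alpha[\mu]$.
\end{definition}

Apart from activity, these statements depend only on the intersections of the sets $N_t$ with
$$
I(x) := \{ \eta \} \cup (\alpha+1) \cup \{ k_\eta \res \gamma : \gamma \le \alpha \}.
$$
Two models of the same height which contain $x$ have the same intersection with $I(x)$.

\begin{definition}
A \emph{$\xi$-frame} is a $\xi$-preframe satisfying the following, for all marked models $N$ and $N'$.
\begin{enumerate}
\item[(F1)] $N$ has a full cover at each layer above $\h(N)$.
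\item[(F2)] At each layer $\nu$ above $\h(N)$ and $\h(N')$, the maps $c^N_\nu$ and $c^{N'}_\nu$ agree on $N_\nu \cap N'_\nu$, and $a(N,\nu) \cap N'_\nu \cap \sigma_{N'} \subseteq a(N',\nu)$.
\item[(F3)] If $t > \h(N')$ is open, $x \in \min(\sigma_N,\sigma_{N'}) \times \omega_2$, and $x \in (N'_t \cap N^\infty) \setminus N_t$, then $x$ enters $N$ from the side.
\item[(F4)] Every point in $N^\infty \setminus N$ with coordinate less than $\sigma_N$ enters $N$.
\end{enumerate}
If a point $x = (\eta,\alpha)$ enters $N$ at $\mu$ and $\eta \in N_\mu$, then $(x,N,\mu)$ is a \emph{demand} at $\eta$.
\end{definition}

Let $r \le p$ if the club of $r$ is a subset of that of $p$, $r$ has all layers and points of $p$, and each marked model of $p$ is \emph{strengthened} by one of $r$. This means that the model and its positions at the layers of $p$ are the same, while the marker and the active sets are at least as large. The frame $p \res \sigma$ is obtained by intersecting all markers and active sets with $\sigma$ and deleting the points with coordinate at least $\sigma$. Note that $p \le p \res \sigma$.

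\begin{lemma}\label{union}
Let $u$ be a $\xi$-frame and $r \le u \res \sigma$ a $\sigma$-frame. There is a $\xi$-frame $r + u \le r,u$ such that $r \le (r+u) \res \sigma$. Its points and demands below $\sigma$ are those of $r$, and its other points and demands are those of $u$.
\end{lemma}

\begin{proof}
Add to $r$ the points of $u$. For each marked model $N$ of $u$, choose a marked model $N'$ of $r$ strengthening its restriction. Add a new marked model with the positions of $N'$, whose marker and active sets are the unions of those of $N$ and $N'$. Each such union is the larger of two initial segments, so (F1) holds. The collapsing maps are those of $r$. Each remaining instance of (F2)--(F4) concerns one coordinate, and is inherited from $r$ if it is less than $\sigma$, and from $u$ otherwise.
\end{proof}

The promise made by a marked model refers to the following names, which will be constructed in Section 6.

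\begin{definition}
A \emph{branch system} for $T_\xi$ is a sequence of $\p_{\xi+1}$-names $\dot B_{\delta,i}$, for $\delta < \omega_2$ of cofinality $\omega_1$ and $i < \omega_1$, which is definable in $\HH_{\xi+1}$ and satisfies:
\begin{enumerate}
\item[(B1)] $\dot B_{\delta,i}$ is forced to be a downward closed chain in $T_\xi \res \delta$.
\item[(B2)] It is forced that the set of predecessors of any node on level $\delta$ equals $\dot B_{\delta,i}$ for some $i$.
\item[(B3)] Let $\pi : K \to K'$ be a $(\xi+1)$-isomorphism, $\delta \in K$, and $K \cap \delta = K' \cap \pi(\delta)$. Suppose that $\xi$ is active for some marked model of $p \in \p_{\xi+1}$ at a layer of height $\h(K)$. Then for all $i < \h(K)$, $p$ forces that $\dot B_{\delta,i}$ and $\dot B_{\pi(\delta),i}$ have the same nodes on the levels in $K \cap \delta$.
\end{enumerate}
\end{definition}

Let $M$ be a model and $\alpha \in \sup(M \cap \omega_2) \setminus M$. Then $\delta := \min((M \cap \omega_2) \setminus \alpha)$ has cofinality $\omega_1$. We say that $\alpha$ is \emph{safe over $M$} if for some $i < \h(M)$,
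$$
t_\alpha \notin B_{\delta,i}, \quad \text{and} \quad t_\alpha \res \gamma \in B_{\delta,i} \text{ for all } \gamma \in M \cap \alpha.
$$
This depends only on $M \cap (\delta+1)$. A demand $((\eta,\alpha),N,\mu)$ is \emph{met} if $\alpha$ is safe over $N_\mu$ in the tree at $\eta$.

\begin{definition}\label{condition}
The poset $\p_\xi$ consists of the $\xi$-frames $p$ such that for each coordinate $\eta$ of a point of $p$, the frame $p \res \eta$ is in $\p_\eta$, and it forces that the tree at $\eta$ has no cofinal branch and that all demands of $p$ at $\eta$ are met.
\end{definition}

We call these forced statements the \emph{requirements} of $p$ at $\eta$. If $\sigma < \xi$, $p \in \p_\xi$, and $r \le p \res \sigma$ in $\p_\sigma$, then $r + p \in \p_\xi$. So $\p_\sigma$ is a regular suborder of $\p_\xi$.

\begin{definition}
A pair $(N,\nu)$ is a \emph{$\xi$-anchor} of $p \in \p_\xi$ if $N$ is a marked model with marker $\xi$, $\nu > \h(N)$ is a layer, $N_\nu$ is a $\xi$-model, $a(N,\nu) = N_\nu \cap \xi$, and some full cover of $N$ at $\nu$ is a $\xi$-model.
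\end{definition}

Anchors persist in extensions. If $\xi$ is active for $N$ at $\nu$ in a condition $p$, then $(N,\nu)$ is a $\xi$-anchor of $p \res \xi$.

\begin{lemma}\label{add}
Let $p \in \p_\xi$.
\begin{enumerate}
\item Any tame $\xi$-model $N$ with $p \in N$ can be added to $p$ with marker $\xi$.
\item For any $\xi$-model $K$ with $p \in K$, we can add a layer $\nu = \h(K)$ at which $K$ is a full cover of every marked model $N$, and $a(N,\nu) = N_\nu \cap \sigma_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Intersect the club with the $N$-closed ordinals. All points are in $N$. For an old marked model $N'$, we have $N'_t \subseteq N_t$ for all $t$, and $N_t \cap (N')^\infty = N'_t$ for open $t > \h(N)$. So there are no new instances of (F3) or (F4).

(2) Use the collapse of $K$ and the sequence of its $\zeta$-types for $\zeta \in K \cap \xi$.
\end{proof}

\begin{inductivehyp}\label{ih}
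For an ordinal $\xi$:
\begin{enumerate}
\item $\p_\xi$ is $\omega_2$-c.c.;
\item if $(N,\nu)$ is a $\xi$-anchor of $p \in \p_\xi$ and $D \in N_\nu$ is a maximal antichain of $\p_\xi$, then $D \cap N_\nu$ is predense below $p$;
\item if $\xi$ is a successor, then the tree at $\xi$ has a branch system.
\end{enumerate}
\end{inductivehyp}

By Lemma \ref{add}, (1) and (2) imply that $\p_\xi$ preserves $\omega_1$. If the hypothesis holds below $\xi$, then $\p_\xi$ is defined. Under this assumption we prove (1), (2), and (3) for $\xi$ in Sections 3, 5, and 6 respectively.

For a successor coordinate $\eta$, let $\Ob(N,\mu)$ be the set of $\alpha \in \sup(N \cap \omega_2) \setminus N_\mu$ such that $N_\mu \cap \alpha \subseteq \alpha[\mu]$ and $\alpha$ is not safe over $N_\mu$. These are the obstacles which $N$ presents to other models. The next lemma says that there are few of them.

\begin{lemma}\label{obstacle}
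Assume Inductive Hypothesis \ref{ih} for a successor $\eta$. Let $(N',\mu)$ be an $\eta$-anchor of $p \in \p_\eta$, and let $N$ be a marked model such that $N$ and $N'$ have $\eta$-isomorphic covers at $\mu$. Then $p$ forces: if $\alpha,\beta \in N'_\mu \cap \Ob(N,\mu)$, and $t_\alpha \res \gamma = t_\beta \res \gamma$ for some $\gamma \le \alpha,\beta$ in $N'_\mu \setminus N_\mu$, then $t_\alpha$ and $t_\beta$ are comparable.
\end{lemma}

\begin{proof}
Let $a := N_\mu \cap N'_\mu \cap \omega_2$. Let $\delta$ and $\delta'$ be the least ordinals of $N_\mu \setminus a$ and $N'_\mu \setminus a$. Then $\delta' \le \gamma$. Since $N_\mu \cap \alpha \subseteq \alpha[\mu] \subseteq N'_\mu$, we have $N_\mu \cap \alpha = a$, and likewise for $\beta$. In particular $\cf(\delta) = \omega_1$. The isomorphism between the covers sends $\delta'$ to $\delta$.

By (B2) and the genericity of the anchor, there is $i < \mu$ such that $B_{\delta',i}$ is the set of predecessors of $t_\alpha \res \delta' = t_\beta \res \delta'$. By (B3), $B_{\delta,i}$ contains the restrictions of $t_\alpha$ and $t_\beta$ to all levels in $a$. Neither ordinal is safe over $N_\mu$, so both nodes are in the chain $B_{\delta,i}$.
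\end{proof}

\section{The chain condition}

Fix $\xi$, and assume Inductive Hypothesis \ref{ih} below $\xi$. Let $\HH_\xi^+$ be $\HH_\xi$ expanded by its satisfaction relation. A \emph{root} is a countably closed $R \prec \HH_\xi^+$ of size $\omega_1$. Fix a root $R$.

\begin{definition}
Two $\xi$-frames $p^0$ and $p^1$ are \emph{matched} if they have the same club, the same layers, and the same points in $R$, and whenever $N$ and $N'$ are marked models on different sides, (F2) holds for the members of $R$ and (F3) holds for $x \in R$.
\end{definition}

A \emph{cut} is a pair $\sigma = (\sigma^0,\sigma^1)$ of ordinals at most $\xi$ with $R \cap \sigma^0 = R \cap \sigma^1$. Let $\p^R_\sigma$ be the set of matched pairs in $\p_{\sigma^0} \times \p_{\sigma^1}$. Cuts and pairs are ordered componentwise. Lemma \ref{union}, applied on both sides of a cut, preserves being matched, by the same proof. So $\p^R_\sigma$ is a regular suborder of $\p^R_{\sigma'}$ when $\sigma \le \sigma'$. Lemma \ref{add} can also be applied to both sides at once.

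A \emph{shift} of a $\xi$-model $M$ is a $\xi$-isomorphism $j$ from $M$ onto a $\xi$-model which fixes $M \cap R$ pointwise and satisfies $j[M] \cap R = M \cap R$. Restrictions and compositions of shifts are shifts, and shifts preserve being matched.

\begin{lemma}\label{shift}
For any $\xi$-model $M$ and any set $Z$ of size $\omega_1$, there is a shift $j$ of $M$ with $j[M] \cap Z \subseteq R$.
\end{lemma}

\begin{proof}
Let $c := M \cap R$. The $\xi$-type of $M$, and the restriction of its collapsing map to $c$, are in $R$. Suppose that for some $Z$ of size $\omega_1$, no $\xi$-model $M'$ with the same data satisfies $M' \cap Z \subseteq c$. Then there is such a $Z$ in $R$. But then $Z \subseteq R$, and $M' = M$ gives a contradiction. Now apply this to $Z \cup R$.
\end{proof}

Let $K$ be a $\xi$-model of height $\nu$, and let $\pi : K \to K'$ be a shift with $K' \cap K^\infty \subseteq R$. Let $K^*$ be the least model containing $K$ and $K'$. For a matched pair of conditions $(p^0,p^1) \in K$, define its \emph{sum} as follows. Add the layer $\nu$ to $p^0$ and to $\pi(p^1)$ by Lemma \ref{add}(2), using $K$ and $K'$. Take all marked models and points of the two results. Keep the common club up to and including $\nu$, and above $\nu$ use the $K^*$-closed ordinals $t \ge \h(K^*)$.

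\begin{lemma}\label{sum}
The sum is a frame. Each of its demands is a demand of $p^0$ or of $\pi(p^1)$, or else has the form $((\eta,\alpha),\pi(N),\nu)$, where $(\eta,\alpha)$ is a point of $p^0$, $\eta \in R$, $\alpha \notin R$, and $N$ is in $p^1$.
\end{lemma}

\begin{proof}
The set $K \cap K'$ is contained in $R$ and fixed by $\pi$, which gives (F2). For open $t > \nu$ and any marked model $N$ we have $K^*_t \cap N^\infty = N_t$, so (F3) is vacuous at $t$. The other instances of (F3) and (F4) with $x \in R$ hold because the pair is matched. If $x \in K' \setminus R$, then $x \notin K^\infty$.

It remains to consider $x = (\eta,\alpha) \in K \setminus R$ and a marked model $N$ of $\pi(p^1)$ with $x \in N^\infty$. Then $x \notin N_\nu$, and $x \in N_t$ for open $t > \nu$. Each $\gamma \in N_\nu \cap (\alpha+1)$ is in $K' \cap K^\infty \subseteq K$. So $k_\eta \res \gamma$ is a member of $K$ which lies in a set of size at most $\omega_1$ definable from $\gamma$, and hence it is in $N_\nu$. Thus $x$ enters $N$ at $\nu$ from the side. If $\eta \in N_\nu$, then $\eta \in R$.
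\end{proof}

A \emph{doubling} of a $\xi$-model $M$ is a triple $(j,K,\pi)$, where $j$ is a shift of $M$, $j[M] \in K$, and $K$ and $\pi$ are as above. The sum of a pair in $M$ under this doubling means the sum of its image under $j$.

\begin{lemma}\label{double}
Let $M$ be a $\xi$-model and $r \in M \cap \p_\xi$.
\begin{enumerate}
\item Under some doubling of $M$, the sum of $(r,r)$ has an extension in $\p_\xi$.
\item Suppose that $\eta \in M \cap R \cap \xi$ is a successor, $r \in \p_\eta$ forces that the tree at $\eta$ has no cofinal branch, and $a \subseteq (M \cap \omega_2) \setminus R$ is finite. Then under some doubling $(j,K,\pi)$ of $M$, the sum of $(r,r)$ has an extension in $\p_\eta$ which forces: $j(\alpha)$ is safe over $\pi(j(N))_{\h(K)}$ whenever $\alpha \in a$, $N \in M$ is a model, and $j(\alpha) \in \pi(j(N))^\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
If no point of $r$ has its coordinate in $R$, then the sum is already a condition. If $\eta$ is the largest such coordinate, then (1) for $r$ follows from (2) for $r \res \eta$ by Lemmas \ref{union} and \ref{sum}. So it suffices to prove (2) by induction on $\eta$, and we may use (1) for members of $\p_\eta$.

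By Lemma \ref{shift}, fix shifts $j_\iota$ of $M$, for $\iota < \omega_2$, whose ranges are disjoint outside $R$. Since $\p_\eta$ is $\omega_2$-c.c., some generic filter contains $j_\iota(r)$ for $\omega_2$ many $\iota$. Work in the extension. Let $\delta := R \cap \omega_2$ and $u^\alpha_\iota := t_{j_\iota(\alpha)}$. Thin out the indices so that $u^\alpha_\iota \res \delta$ depends only on $\alpha \in a$.

We now use a standard argument going back to \cite{BMR}. Take a uniform ultrafilter on the remaining indices. For each $\alpha$, the nodes which lie below $u^\alpha_\iota$ for almost all $\iota$ form a chain, which is bounded. So for almost all $\iota$, the node $u^\alpha_\iota$ is incomparable with $u^\alpha_{\iota'}$ for almost all $\iota'$. Hence there is a set $e$ of $|a|+1$ indices such that for each $\alpha \in a$, the nodes $u^\alpha_\iota$ for $\iota \in e$ are pairwise incomparable.

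Back in the ground model, let $r^* \in \p_\eta$ extend $j_\iota(r)$ for $\iota \in e$ and force these facts. Add to $r^*$ a tame $\xi$-model $N^*$, with marker $\eta$, which contains $\delta$ and each $j_\iota[M]$ for $\iota \in e$. Apply (1) to $r^*$ and a $\xi$-model containing it. We get a doubling $(j^*,K,\pi)$ and, after restricting, an extension $s \in \p_\eta$ of the sum.

Let $\nu := \h(K)$. Apply Lemma \ref{obstacle} with $N' = j^*(N^*)$, $N = \pi(N')$, and $\gamma = j^*(\delta)$. For each $\alpha \in a$, $s$ forces that at most one of the ordinals $j^*(j_\iota(\alpha))$ is not safe over $N_\nu$. So an extension of $s$ forces, for some $\iota \in e$, that all of them are safe. Let $j := j^* \circ j_\iota$. The models mentioned in (2) are subsets of $N$, so safety passes to them.
\end{proof}

\begin{proposition}\label{cc}
The poset $\p_\xi$ is $\omega_2$-c.c.
\end{proposition}

\begin{proof}
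Suppose that $D$ is an antichain of size $\omega_2$. Choose the root $R$ to contain $D$. Pick $r \in D \setminus R$, and apply Lemma \ref{double}(1) to a model containing $r$ and $D$. Then $j(r)$ and $\pi(j(r))$ are distinct compatible members of $D$.
\end{proof}

The rest of this section relates matched pairs to single conditions.

\begin{lemma}\label{realize}
Let $(p^0,p^1)$ be a matched pair of conditions in a $\xi$-model $M$. There are shifts $j_0$ and $j_1$ of $M$ such that $j_0(p^0)$ and $j_1(p^1)$ are compatible. In particular, $p^0$ and $p^1$ do not extend incompatible members of $R \cap \p_\xi$.
\end{lemma}

\begin{proof}
Let $\eta_0 < \dots < \eta_{n-1}$ be the coordinates in $R$ of points of $p^0$, and let $\eta_n := \xi$. For each $l \le n$ we find shifts $j_0,j_1$ and a matched pair of conditions $q^i \le j_i(p^i)$, with no additional points, such that $q^0 \res \eta_l$ and $q^1 \res \eta_l$ are compatible. Note that the two halves of a sum, each taken with all layers and the club of the sum, form a matched pair of conditions.

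For $l = 0$, take the halves of any sum of $(p^0,p^1)$. Given the pair for $l < n$, let $r \in \p_{\eta_l}$ be a common extension. Apply Lemma \ref{double}(2) to a model containing all of these objects, where $a$ is the set of $\alpha \notin R$ such that $(\eta_l,\alpha)$ is a point of $q^0$. Let $s$ be the resulting condition, and let $u$ be the sum of $(q^0,q^1)$ under the same doubling. Then $s \le u \res \eta_l$, and $s + (u \res \eta_{l+1})$ is a condition by Lemma \ref{sum}. So the halves of $u$ work for $l+1$.
\end{proof}

\begin{lemma}\label{restrict}
Assume Inductive Hypothesis \ref{ih}(2) for $\xi$. Let $q \in \p_\xi$ have $\xi$-anchors $(N^0,\lambda)$ and $(N^1,\lambda)$. For $i < 2$, let $\varphi_i : M \to N^i_\lambda$ be a $\xi$-isomorphism fixing $M \cap R$ pointwise, and let $e_i \subseteq M \cap \p_\xi$ be finite with $q \le \varphi_i(d)$ for all $d \in e_i$. Then there is a matched pair of conditions whose side $i$ extends every member of $e_i$.
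\end{lemma}

\begin{proof}
First we extend $q$ so that each requirement at a coordinate $\eta$, concerning only a point and a model in $N^i_\lambda$, is forced by a member of $N^i_\lambda \cap \p_\eta$ which $q$ extends. By genericity some such member is compatible with $q$. We get below it by passing to $r + q$ for some $r \in \p_\eta$, and this creates new requirements only below $\eta$. So if we treat the largest coordinate first, the process ends.

Let side $i$ consist of the layers below $\lambda$, and the preimages under $\varphi_i$ of those points and marked models of $q$ which lie in $N^i_\lambda$. Before taking preimages, round each marker up to the next member of $N^i_\lambda$. The active sets at layers below $\lambda$ are in $N^i_\lambda$, being initial segments of countable sets in it. On both sides use the club of $q$ below $\lambda$, followed by the $M$-closed ordinals from $\lambda$ on.

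The property required of markers and (F1) hold by the elementarity of $N^i_\lambda$ and are transferred by $\varphi_i$. Property (F3) is vacuous for $t \ge \lambda$. All other instances of (F2)--(F4), on one side or across the sides for members of $R$, are preimages of instances in $q$. The sides have the same points in $R$, and they are conditions by the first paragraph.
\end{proof}

\begin{lemma}\label{sides}
Assume Inductive Hypothesis \ref{ih}(2) for $\xi$. If $\sigma$ is a cut and $D$ is dense open in $\p_{\sigma^i}$, then the pairs with side $i$ in $D$ are dense in $\p^R_\sigma$.
\end{lemma}

\begin{proof}
Given a pair, add a $\xi$-anchor $(N,\lambda)$ to both sides, where $N$ contains the pair and a maximal antichain $D_0 \subseteq D$. Lemma \ref{realize} gives shifts $j_0,j_1$ and a common extension $q$ of the shifted sides. By genericity, we may assume that $q \le j_i(d)$ for some $d \in D_0 \cap N_\lambda$. Apply Lemma \ref{restrict} with $M = N_\lambda$, and restrict the result to $\sigma$.
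\end{proof}

\section{Preparation for the preservation of $\omega_1$}

This section and the next prove the following result.

\begin{proposition}\label{reflect}
\begin{enumerate}
\item Let $(Q,\nu)$ be a $\xi$-anchor of $q \in \p_\xi$, and let $E \in Q_\nu$ be a subset of $\p_\xi$ of size at most $\omega_1$. If $q$ extends a member of $E$, then some extension of $q$ extends a member of $E \cap Q_\nu$.
\item The same holds for $q \in \p^R_{(\xi,\xi)}$ and $E \subseteq \p_\xi \times \p_\xi$, provided that $(Q,\nu)$ is a $\xi$-anchor of both sides, $R \in Q$, and there is $f \in Q \cap R$ mapping $\omega_2$ onto some $A \prec \HH_\xi$ with $\omega_2 \cup \{ E \} \subseteq A$.
\end{enumerate}
\end{proposition}

Part (1) and Proposition \ref{cc} give Inductive Hypothesis \ref{ih}(2) for $\xi$. So Lemma \ref{sides} is available in the proof of (2), and it allows us to extend a pair so that one side decides a given statement.

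We write one proof for both parts, in the language of (2). Thus a condition is a pair, each marked model and point belongs to a side, and statements about it are forced by that side. For (1), there is just one side, a cut is an ordinal, and all references to $R$, $f$, and $A$ are to be omitted.

\begin{lemma}\label{guide}
We may assume that both sides of $q$ have a marked model $J \in Q_\nu \cap A$ with marker $\xi$ which contains $E$, $\xi$, and $R \cap \xi$. In any extension, $J$ has the same position on the two sides at each layer $\mu \ge \nu$.
\end{lemma}

\begin{proof}
The set $R \cap \xi$ is definable from $\xi$ and $R \cap \omega_2$, so it is in $A$. By the elementarity of $Q_\nu \cap A$, it contains a tame model $J$ which contains the given sets and admits the marker $\xi$. Choose an open $s < \nu$, above $\h(Q)$ and all lower layers, with $J \in Q_s$. Replace $J$ by $J_s$. Then $J_t = Q_t \cap J^\infty$ for all open $t \ge s$.

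Give $J$ the positions and active sets induced by $Q$. Then (F1), (F2), and the instances of (F3) with $N' = J$ are inherited from $Q$. A pair $x$ which has to enter $J$ is outside $Q_s$ and has to enter $Q$ in the same way. As $I(x) \subseteq J^\infty$, it enters $J$ as required, and the resulting demand is equivalent to the one for $Q$.

Finally, $J = f(\beta)$ for some $\beta \in Q_\nu \cap \omega_2$. So its position at $\mu$ is $c^Q_\mu(f)(\ot(\beta[\mu]))$, which is the same on both sides because $f \in R$.
\end{proof}

Call the layers $\mu \ge \nu$ \emph{upper}. A \emph{fork at $\mu$} is a point $(\eta,\alpha)$ which enters $J$ at an upper layer $\mu$ and satisfies $\eta \in J_\mu$.

\begin{lemma}\label{nice}
We may assume that for each point $x = (\eta,\alpha)$ of $q$ in $J^\infty$, the following are forced by members of $J^\infty \cap \p_\eta$ which $q$ extends.
\begin{enumerate}
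\item The requirements concerning $x$ and $J$, or $x$ and a model in $J^\infty$.
\item If $x$ is a fork at $\mu$ and $\delta = \min((J_\mu \cap \omega_2) \setminus \alpha)$: that a specific $B = B_{\delta,i}$ witnesses that $\alpha$ is safe over $J_\mu$.
\item For such a fork, each marked model $N \in J^\infty$ on its side, and each layer $\mu' \ge \mu$ with $\eta \in a(N,\mu')$: that for a specific $\gamma \in J_\mu \cap \delta$, no $\beta \in J_\mu \cap (\gamma,\delta)$ with $t_\beta \res \gamma \in B$ and $t_\beta \notin B$ is in $\Ob(N,\mu')$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that some $\gamma$ as in (3) is forced to exist. If $J_\mu \cap \delta \subseteq N_{\mu'}$, take $\gamma = 0$. Otherwise let $\gamma_0$ be the least member of $(J_\mu \cap \delta) \setminus N_{\mu'}$. If $\gamma_0$ does not work, let $\gamma$ be a counterexample $\beta$. A counterexample $\beta'$ for this $\gamma$ would give incomparable nodes $t_\beta$ and $t_{\beta'}$ which agree on level $\gamma_0$. This contradicts Lemma \ref{obstacle} for $N$ and $J$ at $\mu'$.

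All of the statements have their parameters in $J^\infty$, since $J_\mu \cap \delta = \delta[\mu]$. As $J^\infty \prec \HH_\eta$, each is decided by a maximal antichain in $J^\infty$, which is a subset of $J^\infty$ by the chain condition. Now treat the coordinates from the largest down, as in Lemma \ref{restrict}.
\end{proof}

\begin{definition}
An open ordinal $\varepsilon < \mu$ \emph{separates} a condition at an upper layer $\mu$ if it is above all layers and heights of marked models which are less than $\mu$, and $W := J_\varepsilon$ satisfies the following for all marked models $N$.
\begin{enumerate}
\item[(S1)] If $\h(N) < \mu$, then $N_t \cap J_\mu = J_t \cap N_\mu$ for all open $t \in [\varepsilon,\mu]$, and $N_\varepsilon$ contains the least member of $(N_\mu \cap \omega_2) \setminus J_\mu$, if there is one.
\item[(S2)] $W$ contains all points lying in $J_\mu$, and the ordinals $\gamma$ of Lemma \ref{nice}(3) for the forks at $\mu$.
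\item[(S3)] For each layer $\mu' \ge \mu$, $W$ contains the least member of $(J_\mu \cap \omega_2) \setminus N_{\mu'}$, if there is one, and a set $Z$ with $J_\mu \cap Z = J_\mu \cap N_{\mu'} \cap \xi$.
\end{enumerate}
\end{definition}

By shrinking its club, we can arrange that $q$ is separated at each upper layer $\mu$. To see this, let $K$ be a cover of $Q$ at $\mu$ on the side of $N$. Let $N^- \in K$ be the set which collapses to the position of $N$. By (F2), the isomorphism from $K$ to a cover of $N$ fixes $Q_\mu \cap N_\mu$. So for $t < \mu$,
\begin{equation}\label{pull}
N_t \cap Q_\mu = N^-_t \cap N_\mu \cap Q_\mu.
\end{equation}
There is a club in $K$ of ordinals $t$ with $N^-_t \cap J^\infty = J_t \cap (N^-)^\infty$. Its members below $\mu$ satisfy the equation in (S1), and its intersection with $\mu$ is in $\bar K_\mu$. Choose a large enough open $\varepsilon$ in these finitely many clubs, using Lemma \ref{trace} for (S3). Then intersect the club of $q$ with them on the interval $(\varepsilon,\mu)$.

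The condition $q$ is now fixed. Let $\nu = \mu_0 < \dots < \mu_m$ be its upper layers and $\varepsilon_0,\dots,\varepsilon_m$ separating ordinals. Let $F$ be obtained from $q$ by keeping only $J$ and the marked models and points in $J^\infty$, and rounding markers up to members of $J^\infty$. By Lemma \ref{nice}(1), $F$ is a condition. It extends a member of $E$, since $E \subseteq J^\infty$.

\begin{definition}
An \emph{option} is a condition $y$ which extends a member of $E$ and has the following form.
\begin{enumerate}
\item Its marked models are $J$, with marker $\xi$ on both sides, and members of $J^\infty$. Its points are in $J^\infty$. They come with enumerations, and each side has as many of them as in $F$.
\item Its layers are those of $q$ below $\nu$, followed by upper layers $\mu^y_0 < \dots < \mu^y_m$, at which $J$ has the same position on both sides. It has a fork at $\mu^y_j$ iff $F$ has one at $\mu_j$.
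\item For each fork at a coordinate $\eta$, $y \res \eta$ forces (2) and (3) of Lemma \ref{nice}, for designated values of $i$ and $\gamma$.
\item It is separated at each $\mu^y_j$ by a designated ordinal $\varepsilon^y_j$.
\end{enumerate}
\end{definition}

So $F$ is an option. All of its components except the club are in $Q^\infty$. Replace its club by the least one for which it is an option. Since $Q^\infty \prec \HH_\xi$, we then have $F \in Q^\infty$.

Let $y$ be an option, $\mu := \mu^y_j$, $\varepsilon := \varepsilon^y_j$, and $W := J_\varepsilon$. The \emph{$j$-record} of $y$ lists the following, where models and points are referred to by their indices:
\begin{itemize}
\item the earlier records, $\varepsilon$, and the club below $\varepsilon$;
\item the layers below $\mu$, all positions at them, and the points in $J_\mu$;
\item for each $N$ with $\h(N) < \mu$, the objects $\h(N)$, $\sigma_N \cap W$, $\langle N_t \cap W : t \le \varepsilon \rangle$, and, for each layer $\rho \in (\h(N),\mu)$, $c^N_\rho \res W$ and $a(N,\rho) \cap W$;
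\item for each fork at $\mu$, the ordinals $\eta$, $\delta$, and $i$.
\end{itemize}

\begin{lemma}\label{record}
The $j$-record of $F$ is in $Q_{\mu_j}$.
\end{lemma}

\begin{proof}
Only the third item needs an argument. By Lemma \ref{trace}, $N_\mu \cap W \in Q_\mu$. By \eqref{pull}, the sequence $\langle N_t \cap W : t \le \varepsilon \rangle$ is in the cover $K$ of $Q$. So is $c^N_\rho \res W$, which is computed from $N^-$ and the position of $N$ at $\rho$. An enumeration of $W$ in $Q_\mu$ codes these objects by reals, and $K$ and $Q_\mu$ have the same reals. The sets $\sigma_N \cap W$ and $a(N,\rho) \cap W$ are initial segments of countable sets of ordinals in $Q_\mu$.
\end{proof}

Fix a set in $Q_\nu$ of size $\omega_1$ which contains $F$. Let $Y$ be the collection of options in it with the same $0$-record as $F$. Then $Y \in Q_\nu$.

Suppose that $y$ has forks at $\mu = \mu^y_j$, and let $\eta^*$ be the largest of their coordinates. Let $\Sigma$ be the least cut such that $\eta \le \Sigma^i$ for each fork $(\eta,\alpha)$ at $\mu$ on side $i$, and $\eta \le \Sigma^0,\Sigma^1$ if moreover $\eta \in R$. Both $\eta^*$ and $\Sigma$ are determined by the $j$-record, and $\Sigma \le (\eta^*,\eta^*)$. We claim that
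\begin{equation}\label{active}
\text{every member of } J_\mu \cap \Sigma^i \text{ is active for } J \text{ at } \mu \text{ on side } i.
\end{equation}
This is clear for $\beta$ below the coordinate of a fork on side $i$. For any other $\beta$, the ordinal $\min((R \cap \xi) \setminus \beta)$ exists, is in $J_\mu$, and is at most the coordinate of a fork on the other side. So it is active on that side, and hence on both.

A \emph{partial cover} for $y$ at $\mu$ is a cover of $J$ at $\mu$ which fits all members of $J_\mu \cap \eta^*$. The \emph{pattern} of $y$ in a cover at $\mu$ is the list of the members of the cover which collapse to $O \cap \mu$ and to the positions at $\mu$ of the marked models of $y$. From now on, a full cover of $J$ is one which is full for both sides.

Let $Y_{m+1} := Y$. Let $Y_j$ be the set of $y \in Y_{j+1}$ with the following property:
\begin{quote}
for every $z \in H(\omega_3)$ there is $w$ such that for every $z' \in H(\omega_3)$ there is $y' \in Y_{j+1}$, with the same $j$-record as $y$, which has at $\mu^{y'}_j$ a full cover of $J$ containing $z$ and, if there are forks at this layer, a partial cover containing $z'$ in which its pattern is $w$.
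\end{quote}

\begin{lemma}
$F \in Y_0$.
\end{lemma}

\begin{proof}
Each $Y_j$ is in $Q_\nu$. Suppose that $F \in Y_{j+1} \setminus Y_j$, and let $\mu := \mu_j$. The displayed property depends only on the $j$-record. So by Lemma \ref{record} there is a counterexample $z \in Q_\mu$. Let $Y^* \in Q_\mu$ be the set of $y' \in Y_{j+1}$ with this record which have a full cover of $J$ at $\mu^{y'}_j$ containing $z$.

Let $K$ be a full cover of $Q$ at $\mu$, on a side where the active set of $J$ is largest. Then $K$ witnesses that $F \in Y^*$. If there are no forks at $\mu$, this is a contradiction. Otherwise $K$ is an $\eta^*$-model and a partial cover. Let $w \in K$ be the pattern of $F$ in $K$. The statement that some member of $Y^*$ has a partial cover containing $z'$ with pattern $w$ is expressible in $\HH_{\eta^*}$. It is true for every $z' \in K$, as witnessed by $F$ and $K$. By elementarity it is true for all $z'$, contradicting the choice of $z$.
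\end{proof}

We now arrange finitely many options as the leaves of a tree of depth $m+1$. We speak of its \emph{vertices}. The children of each vertex are linearly ordered, which orders the options lexicographically. An option is \emph{later than} a vertex if it is later than all options above that vertex, and similarly for earlier.

First we fix the shape. A vertex of depth $j \le m$ has one child if $F$ has no fork at $\mu_j$. The numbers of children of the other vertices are chosen in depth-first order, visiting later children first. Suppose that $v$ is the $l$-th of them, where $l \ge 1$. The number of options later than $v$ is already determined. Let $b_v$ be the number of points of $F$, multiplied by the number of pairs $(N,\mu')$ such that $N$ is a marked model and $\mu'$ a layer either of $q$ or of one option later than $v$. Give $v$ exactly $b_v(1 + 2^{l+1})$ children.

Next we fill in the tree by a recursive procedure. Its input is a vertex of depth $j$, some $y \in Y_j$, and a set $z$. At a leaf, it places $y$. Otherwise, it takes $w$ for $y$ and $z$ as in the definition of $Y_j$, and treats the children in increasing order. For a child $v$, let $z'$ list $z$, $w$, and all options and covers chosen at or above the earlier children. Choose $y' \in Y_{j+1}$ and its covers for $z$, $w$, and $z'$. Let $\mu_v := \mu^{y'}_j$, and let $K_v$ be the partial cover, if there is one. Then apply the procedure to $v$, $y'$, and $z'$.

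Let $K_q$ be a full cover of $Q$ at $\nu$ which is a $\xi$-model. Start at the bottom vertex with $F$ and the pattern of $q$ in $K_q$. The existence of a result of the procedure, for some member of $Y_0$ and this pattern, is expressible in $\HH_\xi$. So we can fix such a result in $K_q$. From now on ``option'' means a leaf of this tree. All options are in $K_q \cap Q^\infty = Q_\nu$.

The options above a vertex $v$ of depth $j \le m$ have the same $j$-record. If there are forks in this record, let $\Sigma_v$ be the associated cut.

\section{Preservation of $\omega_1$}

We regard $q$ as later than all options. Suppose that $y$ is an option and $y'$ is later. We call $y$ the \emph{guest} and $y'$ the \emph{host}. If $y'$ is an option, let $v$ be their last common vertex, $j$ its depth, and $v'$ the child of $v$ leading to $y'$. Set $\mu := \mu_{v'}$, $K := K_{v'}$, and $\Sigma := \Sigma_v$. If $y' = q$, set $j := 0$, $\mu := \nu$, $K := K_q$, and $\Sigma := (\xi,\xi)$. Let $\varepsilon$ and $W$ be as in the $j$-record of $y$. The construction gives the following.
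\begin{enumerate}
\item[(H1)] The guest and host have the same layers below $\varepsilon$. The other layers of the guest are in $(\varepsilon,\mu)$, and those of the host are at least $\mu$. The host is separated at $\mu$ by $\varepsilon$, and \eqref{active} holds in it.
\item[(H2)] The guest is in $K$. So its points are in $J_\mu$, and each of its marked models is $J$ or a member of $J_\mu$. The points of the host in $J_\mu$ are those of the guest in $J_{\mu^y_j}$, and they are in $W$.
\item[(H3)] Each marked model of the guest of height below $\varepsilon$ has a \emph{counterpart} in the host, for which the objects in the third item of the $j$-record are the same.
\item[(H4)] For each layer $\rho > \varepsilon$ of the guest, we have chosen a cover $K_\rho \in K$ of $J$ at $\rho$ which contains the pattern of the host in $K$, and fits the coordinates below $\Sigma^i$ which are active for $J$ at $\rho$ on side $i$.
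\item[(H5)] At each layer $\rho \ge \mu$ of the host, some cover of $J$ contains the guest.
\end{enumerate}
Here $K_\rho$ is the partial cover if $y'$ is an option and $\rho = \mu^y_j$, and is the full cover otherwise.

Let $O$ be the intersection of the clubs of $q$ and of all options. By (H4) and (H5), every layer $\rho$ is in $O$, and $O \cap \rho$ is a club in $\bar K_\rho$. We keep the marked models of different options distinct. Each marked model $N$ needs data at the layers $\rho > \h(N)$ which its own option lacks. Below, the data of $J$ at $\rho$ are those it has in any option containing $\rho$, or in $q$.

Suppose that $N$ is in a guest and $\rho \ge \mu$ is in a host. Then $N \subseteq J_\rho$. Give $N$ its position in a full cover of $J$, and let $a(N,\rho) := a(J,\rho) \cap N_\rho \cap \sigma_N$, with $J$ on the side of $N$.

Suppose that $\rho \in (\varepsilon,\mu)$ is in a guest. The \emph{family} of the host consists of the marked models of height less than $\mu$ in all options above $v'$, or in $q$ if the host is $q$. For $N$ in the family, let $\pi_N$ be the isomorphism from $K$ onto a full cover of $N$ at $\mu$. By (H4), $\pi_N^{-1}(N) \in K_\rho$. Give $N$ the position at $\rho$ which makes $\pi_N(K_\rho)$ a cover. Take the smallest active sets at $\rho$ such that the second half of (F2) holds within the family, and such that $a(N,\rho)$ includes $a(J,\rho) \cap N_\rho \cap \sigma_N \cap \Sigma^i$ when $N$ and $J$ are on side $i$.

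Call a nonempty set $S$ of options \emph{$\sigma$-admissible} if $\sigma \le \Sigma_v$ whenever $v$ is the last common vertex of two distinct members of $S$. Let $U(S,\sigma)$ be the restriction to $\sigma$ of the structure which has the club $O$ and all layers, marked models, and points of $q$ and of the members of $S$.

An \emph{external demand} is a triple $(x,N,\mu')$ such that $x = (\eta,\alpha) \notin W$ is a point of a guest, $N$ is a marked model of a host on the same side, $x$ enters $N$ from the side at a layer $\mu' \ge \mu$ of the host, and $\eta \in N_{\mu'}$. It is met iff $\alpha \notin \Ob(N,\mu')$.

\begin{lemma}\label{amalgam}
If $S$ is $\sigma$-admissible, then $U := U(S,\sigma)$ is a matched pair of frames. A condition which extends one side of $U \res \eta$ forces all requirements of that side at $\eta$, except possibly the external demands.
\end{lemma}

\begin{proof}
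When two sides are involved, only members of $R$ are considered. We take $J$ on the side of the model under discussion.

\emph{Properties (F1) and (F2).} First let $\rho < \varepsilon$ be a layer of both a host and a guest, with marked models $N$ and $N'$ respectively. Then $N_\rho \cap N'_\rho \subseteq N_\varepsilon \cap J_\mu \subseteq W$. So (F2) follows from (F2) for $N$ and the counterpart of $N'$. In particular, (F2) holds within each family at its layer $\mu$.

Next consider a family and a layer $\rho \in (\varepsilon,\mu)$ of a guest. We claim that if $\eta \in a(N,\rho)$, then $\eta \in a(N,\mu)$, the cover $\pi_N(K_\rho)$ fits $\eta$, and $J_\rho \cap (\eta+1) \subseteq a(J,\rho)$. Suppose that $\eta$ was put in because it is active for $J$ and less than $\Sigma^i$. By \eqref{active} it is active at $\mu$ for $J$, and hence for $N$. So $\pi_N$ is an $\eta$-isomorphism, and the claim follows from (H4). The claim clearly passes to smaller members of $N_\rho$. It passes from $N$ to another member $N'$ of the family, since $\eta$ is then active for both at $\mu$, and so $\pi_{N'} \circ \pi_N^{-1}$ is an $\eta$-isomorphism. If this step changes sides, then $\eta \in R$, and the last assertion is preserved by the proof of \eqref{active}.

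The claim gives (F1). The maps $\pi_N^{-1}$ agree on common members of the sets $N_\mu$ and fix those which are in $J_\mu$. So (F2) holds at $\rho$ within the family. Since $\sigma \le \Sigma$, in $U$ it also holds between each member of the family and $J$.

Thus every marked model of $U$ satisfies (F2) with $J$ at every layer. Suppose that $N$ is in a host, $N'$ is in a guest, and $\rho > \varepsilon$. Then $N_\rho \cap N'_\rho \subseteq J_\rho$, by (S1) if $\rho \le \mu$ and by (H2) if $\rho > \mu$. So (F2) follows by way of $J$. In each remaining case, either $\rho$ belongs to the options of both models, or the models are in one family for $\rho$, or both are subsets of $J_\rho$. These cases have been covered.

\emph{Properties (F3) and (F4).} Say that $x = (\eta,\alpha)$ is \emph{present at $0$} in a condition if it is one of its points. For $t > 0$ in $O$, say that it is \emph{present at $t$} if $x \in N'_t$ for a marked model $N'$ of the condition with $\h(N') < t$ and $\eta < \sigma_{N'}$. Assume that $x$ is present at $t$, $x \in N^\infty \setminus N_t$, and $\eta$ is less than the marker of $N$ in $U$. We show that $x$ enters $N$, and from the side if $t > 0$. This is inherited if $x$ and $N$ come from the same option or both from $q$. So one comes from a guest and the other from a host. Let $s := \max(t,\varepsilon)$.

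\smallskip
\noindent Case 1: $x$ is in the guest and $x \notin N_{\max(t,\mu)}$. As $x \in J_{\max(t,\mu)}$, it enters $N$ from the side by (F3) in the host. A resulting demand belongs to the host if $x \in W$, and is external otherwise.

\smallskip
\noindent Case 2: $x$ is in the guest, $t < \mu$, $x \in N_\mu$, and $x \in J_s$. By (S1), $x \in N_s$. So $t < \varepsilon$ and $x \in W$. By (H2) or (H3), $x$ is present at $t$ in the host.

\smallskip
\noindent Case 3: $x$ is in the guest, $t < \mu$, $x \in N_\mu$, and $x \notin J_s$. In the guest, $x$ enters $J$ in the required way at some $\rho \in (\varepsilon,\mu)$. By (S1), $N_r \cap I(x) = J_r \cap I(x)$ for all $r \in O \cap [\varepsilon,\mu]$. Together with (F2), this shows that $x$ enters $N$ at $\rho$ in the same way.

Suppose that this gives a demand. Then $\alpha$ is forced to be safe over $J_\rho$. Let $\delta$ be the least ordinal of $J_\rho$ above $\alpha$. If $\delta \in N_\mu$, then $\delta \in N_\rho$, and safety over $N_\rho$ is the same statement. Otherwise, by (S3), $\delta$ is the least ordinal in $J_\mu \setminus N_\mu$. By (S1), $N_\rho$ has no ordinal above $\alpha$ in $J_\mu \cap \delta$, and its least ordinal $\delta'$ above $\alpha$ is the least ordinal in $N_\mu \setminus J_\mu$. So $J_\mu \cap \delta = N_\mu \cap \delta'$. Now $\eta$ is active at $\mu$ for $J$ and $N$ by \eqref{active}. So the isomorphism between their full covers is an $\eta$-isomorphism, and it sends $\delta$ to $\delta'$. By (B3), $\alpha$ is safe over $N_\rho$.

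\smallskip
\noindent Case 4: $x$ is in the host and $x \notin J_{\max(t,\mu)}$. Since $N^\infty \subseteq J^\infty$, $x$ enters $J$ in the required way at a layer at least $\mu$. For open $r \ge \mu$ we have $N_r = J_r \cap N^\infty$. So $x$ enters $N$ in the same way, and a resulting demand is equivalent to the one for $J$.

\smallskip
\noindent Case 5: $x$ is in the host and $x \in J_{\max(t,\mu)}$. Then $t < \mu$, as $x \notin N_t$. If $t = 0$, then $x$ is a point of the guest by (H2). Otherwise $x \in J_s$ by (S1). If $x \notin N_s$, apply (F3) to $J$ and $N$ in the guest. If $x \in N_s$, then $t < \varepsilon$ and $x \in W \cap N_\varepsilon$. By (F3) in the host, $x$ enters the counterpart of $N$ from the side at a layer below $\varepsilon$. As $N_\varepsilon \cap I(x) \subseteq W$, and likewise for the counterpart, (H3) transfers this to $N$.
\end{proof}

\begin{lemma}\label{fork}
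The point in an external demand is a fork of the guest $y$ at $\mu^y_{j'}$ for some $j' \ge j$.
\end{lemma}

\begin{proof}
Let the demand be $((\eta,\alpha),N,\mu')$. By (H2), the point enters $J$ at some $\rho = \mu^y_{j'}$ with $j' \ge j$. Since $\alpha \in J_\mu \setminus N_{\mu'}$, the least ordinal $\gamma$ in $J_\mu \setminus N_{\mu'}$ is at most $\alpha$. By (S3), $W$ contains $\gamma$ and a set $Z$ with $J_\mu \cap Z = J_\mu \cap N_{\mu'} \cap \xi$. So $\eta \in Z$.

For distinct $\zeta,\zeta' \in J_\mu \cap Z$, the first difference of $k_\zeta$ and $k_{\zeta'}$ is in $J_\mu \cap N_{\mu'}$, and so is less than $\gamma$. By elementarity, the map $\zeta \mapsto k_\zeta \res \gamma$ is injective on $Z$. But $Z$, $\gamma$, and $k_\eta \res \gamma$ are in $J_\rho$. Hence $\eta \in J_\rho$.
\end{proof}

Let $v$ be a vertex whose record lists forks. For each index listed there and each child $c$ of $v$, the options above $c$ have a common fork $(\eta,\alpha_c)$ at $\mu_c$ with that index. The ordinals $\eta$, $\delta$, and $i$ do not depend on $c$. We refer to such an index as a \emph{fork of $v$}.

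\begin{lemma}\label{count}
Fix a fork of $v$, with coordinate $\eta$, and a set $S$ of options. Let $G$ be generic for $\p_\eta$ and contain the restrictions to $\eta$ of $q$ and of all members of $S$, on the side of this fork. Say that a child $c$ \emph{fails} if some external demand for $(\eta,\alpha_c)$, with a guest in $S$ above $c$ and a host in $S \cup \{ q \}$, is not met. Then the number of failing children is at most the number of pairs $(N,\mu')$ counted in the definition of $b_v$.
\end{lemma}

\begin{proof}
Consider only children below members of $S$, and let $B := B_{\delta,i}$. For each of them, $t_{\alpha_c} \notin B$, while $t_{\alpha_c} \res \gamma \in B$ for all $\gamma \in J_{\mu_c} \cap \delta$. If $c$ is earlier than $c'$, then $\alpha_c \in J_{\mu_{c'}} \cap \delta$. So the nodes $t_{\alpha_c}$ are pairwise incomparable.

By Lemma \ref{fork}, a host as in the statement is above a later child $c'$ of $v$, or is later than $v$. In the first case, apply Lemma \ref{nice}(3) in the host to the fork $(\eta,\alpha_{c'})$. The ordinal $\gamma$ there is in $W \subseteq J_{\mu_c}$ by (S2). So $\alpha_c \notin \Ob(N,\mu')$, and the demand is met.

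In the second case, fix $N$ and $\mu'$ in the host. The least ordinal $\gamma$ in $J_\mu \setminus N_{\mu'}$ is in $W$, and so in every $J_{\mu_c}$. If $c$ has a demand for $N$ and $\mu'$, then $\gamma < \alpha_c$ and $t_{\alpha_c} \res \gamma \in B$. By Lemma \ref{obstacle} for $N$ and $J$ at $\mu'$, at most one of these ordinals $\alpha_c$ is in $\Ob(N,\mu')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reflect}]
A \emph{state} is a triple $(\sigma,S,r)$, where $S$ is $\sigma$-admissible and $r \in \p^R_\sigma$ extends $U(S,\sigma)$. There is a state with $\sigma = (0,0)$ in which $S$ consists of all options. It suffices to reach a state with $\sigma = (\xi,\xi)$. For then $r$ extends $q$ and an option, and this option is in $Q_\nu$ and so extends a member of $E \cap Q_\nu$.

Let $\sigma' \ge \sigma$ be a cut such that no point on side $i$, of $q$ or of an option, has its coordinate strictly between $\sigma^i$ and $(\sigma')^i$. A \emph{move} to $\sigma'$ has four steps.
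\begin{enumerate}
\item Extend $r$ to decide the external demands at $\sigma^i$, on each side $i$ with $\sigma^i < (\sigma')^i$. We say that the forks at these coordinates are \emph{examined}.
\item Delete from $S$ all options above failing children.
\item At each remaining vertex $v$ with $\sigma' \not\le \Sigma_v$, \emph{select} one remaining child and delete the options above the others. Let $S'$ be the resulting set.
\item Pass to $(\sigma',S',r + U(S',\sigma'))$.
\end{enumerate}
If $S'$ is nonempty, the result is a state by Lemmas \ref{union} and \ref{amalgam}. Each fork will be examined once. So by Lemma \ref{count}, at most $b_v$ children of $v$ ever fail.

For (1), move through the finitely many coordinates of points in increasing order. A child of $v$ is selected only after all forks of $v$ have been examined. As $v$ has more than $b_v$ children, the set of options is never empty. This proves (1).

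For (2), do the same using cuts with equal components, except when crossing a maximal interval $[\zeta,\zeta')$ of $\xi \setminus R$ which contains coordinates of points. There are finitely many such intervals. Suppose that we have reached a state $((\zeta,\zeta),S,r)$. Let $\mathcal V$ be the set of remaining vertices $v$ at which no selection has been made and $(\zeta',\zeta') \not\le \Sigma_v$. By the definition of $\Sigma_v$, both of its components are then in $[\zeta,\zeta')$.

Let $G$ be generic for $\p^R_{(\zeta,\zeta)}$ with $r \in G$, and work in $V[G]$. Let $s$ assign a remaining child to each $v \in \mathcal V$. We make two separate runs from the given state. One moves on side $0$ only, to $(\zeta',\zeta)$, and the other on side $1$ only, to $(\zeta,\zeta')$. In step (1), we keep the restriction of the condition to $(\zeta,\zeta)$ in $G$. This is possible by Lemma \ref{sides} and regularity, and we do it by a fixed rule depending only on the current state. In step (3), we select $s(v)$. The run \emph{aborts at $v$} if $s(v)$ has failed by then.

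Choose the values $s(v)$ independently and uniformly at random. A run consults $s(v)$ only after it has examined all forks of $v$ on its side. So the set of children of $v$ which have failed by then depends only on the other values of $s$. If $v$ is the $l$-th branching vertex, then it has at least $2^{l+1} b_v$ children in the given state. Hence a given run aborts at $v$ with probability at most $2^{-l-1}$. The sum of these bounds over both runs and the finitely many $v$ is less than $1$. Fix $s$ for which neither run aborts.

Let $S^0,r^0$ and $S^1,r^1$ be the results of the two runs. The set $S^0 \cap S^1$ is nonempty. Indeed, at a vertex in $\mathcal V$ we can follow $s$, and at a branching vertex with no selection we can follow a child which has failed neither earlier nor in either run. This set is $(\zeta',\zeta')$-admissible. Choose $r^* \in G$ extending the restrictions of $r^0$ and $r^1$ to $(\zeta,\zeta)$. Then $(r^* + r^0) + r^1$ is in $\p^R_{(\zeta',\zeta')}$ and extends $U(S^0 \cap S^1,(\zeta',\zeta'))$. These objects are in the ground model, so we have crossed the interval. This proves (2).
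\end{proof}

\section{Branch systems}

It remains to verify Inductive Hypothesis \ref{ih}(3). We shift notation and assume that (1) and (2) hold for $\xi$ and $\xi+1$. We construct a branch system for $T := T_\xi$.

Let $g$ be the least bijection from $\omega_2$ onto a countably closed elementary substructure of $\HH_\xi^+$ which includes $\omega_2$. Say that $\delta < \omega_2$ of cofinality $\omega_1$ is \emph{good} if $R_\delta := g[\delta]$ is a root and $R_\delta \cap \omega_2 = \delta$. By \textsf{CH}, there is a club of $\omega_2$, definable in $\HH_{\xi+1}$, whose members of cofinality $\omega_1$ are good.

Suppose that $\pi : K \to K'$ and $\delta$ are as in (B3), and $\pi(\delta) \ne \delta$. Then $K \cap K' \cap \omega_2 = K \cap \delta$. For each $\gamma$ in this set, the next member of the club is in $K \cap K'$, and so is less than $\delta$. By elementarity, $\delta$ is in the club. So $\delta$ and $\pi(\delta)$ are good. Also $\pi$ fixes $K \cap R_\delta = g[K \cap \delta]$ pointwise.

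Consequently, if $\delta$ is not good, we can let $B_{\delta,i}$ be the set of predecessors of $(\delta,i)$, or the empty set if this is not a node.

Now let $\delta$ be good, $R := R_\delta$, and $u \in \{ \delta \} \times \omega_1$. Call $r \in \p_\xi$ \emph{stable for $u$} if $r$ forces that $u \in T$, and there is no matched pair below $(r,r)$ whose sides force different values for $u \res \gamma$, for any $\gamma < \delta$.

\begin{lemma}\label{stable}
Every condition which forces that $u \in T$ has an extension which is stable for $u$.
\end{lemma}

\begin{proof}
For each $\gamma < \delta$, take the least maximal antichain whose members decide $u \res \gamma$ or force that $u \notin T$. Let $E$ be the set of pairs which come from one of these antichains and give different values. Then $|E| \le \omega_1$, and $E$ is in the Skolem hull $A$ of $\omega_2$ in $\HH_\xi$. There is a surjection $f : \omega_2 \to A$ in $R$.

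Extend the given condition to have a $\xi$-anchor $(Q,\nu)$ with $u,E,R,f \in Q$. Extend it further to $r$ which forces $u \res \sup(Q_\nu \cap \delta) = s$, for some $s$. Suppose that $r$ is not stable. By Lemma \ref{sides}, some matched pair below $(r,r)$ extends a member of $E$. By Proposition \ref{reflect}(2), some such pair extends a member of $E \cap Q_\nu$. So its sides force different values for $s \res \gamma$, for some $\gamma \in Q_\nu \cap \delta$.

Since $s$ and $\gamma$ are in $R$, the value of $s \res \gamma$ is decided by a maximal antichain contained in $R$. By Lemma \ref{sides}, we may assume that both sides extend members of this antichain. These members are distinct, which contradicts Lemma \ref{realize}.
\end{proof}

A \emph{seed} is a triple $(u,r,N)$, where $r$ is stable for $u$ and $N$ is a tame $\xi$-model containing $u$ and $r$. A condition in $\p_{\xi+1}$ \emph{carries} this seed if it extends $r$ and has $N$ with marker $\xi+1$. By Lemmas \ref{stable} and \ref{add}, for each $u$ there is a maximal antichain whose members carry a seed for $u$ or force that $u \notin T$. By the chain condition, this gives at most $\omega_1$ many seeds for $\delta$. Making least choices, list them in type $\omega_1$, with repetitions if necessary.

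Let $G$ be generic for $\p_{\xi+1}$, and let $(u,r,N)$ be seed number $i$. A \emph{witness} for it is a triple $(\lambda,N',\varphi)$ such that:
\begin{enumerate}
\item in some member of $G$, $\xi$ is active for the marked model $N'$ at the layer $\lambda$;
\item $\varphi : N_\lambda \to N'_\lambda$ is a $\xi$-isomorphism which maps $N$ onto $N'$ and fixes $N_\lambda \cap R_\delta$ pointwise;
\item $\varphi(r) \in G$.
\end{enumerate}
Let $B_{\delta,i}$ be the downward closure of the set of nodes $\varphi(u) \res \gamma$, where $(\lambda,N',\varphi)$ is a witness and $\gamma \in N_\lambda \cap \delta$. The sequence of the least names for these sets is definable in $\HH_{\xi+1}$.

\begin{proposition}
These names form a branch system.
\end{proposition}

\begin{proof}
Let $(\lambda,N',\varphi)$ be a witness. Suppose that $\h(N) < \mu < \lambda$, and that $\xi$ is active at the layer $\mu$ for some marked model of a member of $G$. By (F2), it is active there for $N'$ in a common extension. So the witness \emph{restricts} to the witness $(\mu,N',\varphi \res N_\mu)$.

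For (B1), it therefore suffices to show that two witnesses $(\lambda,N^0,\varphi_0)$ and $(\lambda,N^1,\varphi_1)$ at the same layer give the same node on each level $\gamma \in N_\lambda \cap \delta$. By the genericity of anchors, for each $k < 2$ there is $d_k \in N_\lambda \cap \p_\xi$ which forces $u \res \gamma = s_k$, for some $s_k$, and satisfies $\varphi_k(d_k) \in G$. Since $s_k \in N_\lambda \cap R$, we have $\varphi_k(u) \res \gamma = s_k$. Lemma \ref{restrict} gives a matched pair whose side $k$ extends $r$ and $d_k$. As $r$ is stable, $s_0 = s_1$.

For (B2), let $u$ be a node on level $\delta$. Some member of $G$ carries a listed seed $(u,r,N)$. By Lemma \ref{add}(2) and density, $(\lambda,N,\mathrm{id})$ is a witness for unboundedly many $\lambda$. So the corresponding chain is the set of predecessors of $u$.

For (B3), we may assume that $\pi(\delta) \ne \delta$. Let $\mu := \h(K)$ and $i < \mu$. Seed number $i$ for $\delta$ is in $K$, and $\pi$ sends it to seed number $i$ for $\pi(\delta)$. Also $N_\mu \cap \delta = K \cap \delta$. By restricting witnesses, each node of $B_{\delta,i}$ on a level in $K \cap \delta$ arises from a witness $(\lambda,N',\varphi)$ with $\lambda \le \mu$. Then $N_\lambda \subseteq K$. Since $\pi$ fixes $K \cap R_\delta$, the triple $(\lambda,N',\varphi \circ \pi^{-1})$ is a witness for the image seed, and it gives the same nodes. The converse is symmetric.
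\end{proof}

This completes the recursion, and Inductive Hypothesis \ref{ih} holds for all $\xi < \omega_3$.

\section{The $\omega_2$-Suslin hypothesis}

Let $\p := \bigcup \{ \p_\xi : \xi < \omega_3 \}$. Each $\p_\xi$ is a regular suborder of $\p$. Any $\omega_2$ many conditions lie in one $\p_\xi$, so $\p$ is $\omega_2$-c.c. Hence every subset of $\omega_2$ in the extension is added by some $\p_\xi$. It follows that $\p$ preserves $\omega_1$, and so it preserves all cardinals.

\begin{thm}
The poset $\p$ forces that every $\omega_2$-Aronszajn tree has an antichain of size $\omega_2$.
\end{thm}

\begin{proof}
Let $G$ be generic and let $T \in V[G]$ be an $\omega_2$-Aronszajn tree. Up to isomorphism, $T = T_\xi$ for some $\xi$, by the chain condition and the choice of our list. Let $\eta := \xi+1$. Some member of $G \cap \p_\eta$ forces in $\p_\eta$ that $T$ has no cofinal branch.

Let $X$ be the set of $t_\alpha$ such that $(\eta,\alpha)$ is a point of a member of $G$. Below the condition just mentioned, we can add $(\eta,\alpha)$ whenever $\alpha \ge \sup(N \cap \omega_2)$ for all marked models $N$. So $|X| = \omega_2$.

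Let $u \in T$. By Lemma \ref{add}, some member of $G$ has a marked model $N$ with $u,\eta \in N$ and $\sigma_N > \eta$. We claim that every $t_\alpha \in X$ below $u$ is in $N$. Otherwise, in some member of $G$, the point $(\eta,\alpha)$ enters $N$ at a layer $\mu$, and $\eta$ is active there. Let $B_{\delta,i}$ witness that $\alpha$ is safe over $N_\mu$. The height of $u$ is at least $\delta$, and $u \res \alpha \notin B_{\delta,i}$. So there is a least $\gamma \le \alpha$ with $u \res \gamma \notin B_{\delta,i}$. It is defined in $V[G \cap \p_\eta]$ from names in $N_\mu$, so $\gamma \in N_\mu$ by the genericity of the anchor $(N,\mu)$. Hence $\gamma < \alpha$, and $t_\alpha \res \gamma = u \res \gamma \notin B_{\delta,i}$. This contradicts the choice of $B_{\delta,i}$.

Thus $X$, with the order of $T$, is a tree of size $\omega_2$ and height at most $\omega_1$. One of its levels has size $\omega_2$, and this level is an antichain of $T$.
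\end{proof}

Since $\omega_1$ and $\omega_2$ are preserved, a $\Box_{\omega_1}$-sequence of $L$ remains one in the extension. This proves the theorem stated in the introduction.

\begin{corollary}
The following theories are equiconsistent:
\begin{enumerate}
\item \textsf{ZFC};
\item \textsf{ZFC} together with the $\omega_2$-Suslin hypothesis;
\item \textsf{ZFC} together with $\Box_{\omega_1}$ and the $\omega_2$-Suslin hypothesis.
\end{enumerate}
\end{corollary}

\end{document}
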